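\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=2.8cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\Lf}{\mathbb{L}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\IH}{I\!H}
\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\half}{\tfrac12}

\title{The cohomology of local systems on the moduli space\\ of abelian threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

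\begin{abstract}
\noindent
Counting curves of genus 3 over finite fields gives the Euler characteristics of the symplectic local systems on $\A_3$. We determine the individual cohomology groups, as Galois representations up to semisimplification, for every highest weight. The answer involves central $L$-values, and also cusp forms on $\GL_3$ that no point count detects. As an application we compute the cohomology of the local systems of weight 4 on $\M_3$.
\end{abstract}

\section{Introduction.}

Each $\lambda=(\lambda_1\geq\dots\geq\lambda_g\geq0)$ defines an $\ell$-adic local system $\V_\lambda$ of weight $|\lambda|=\sum\lambda_i$ on the moduli space $\A_g$ of principally polarized abelian varieties. It has no cohomology when $|\lambda|$ is odd. In this article we find the groups $H^j_c(\A_3,\V_\lambda)$ for all $j$ and $\lambda$.

We write $\Lf=\Q_\ell(-1)$. The space $S_k$ of cusp forms of weight $k$ for $\SL_2(\Z)$ has dimension $s_k$, and $S[k]$ is the associated Galois representation of dimension $2s_k$. We write $t_d$ for the number of everywhere unramified cuspidal automorphic representations of $\mathrm{PGL}_3$ over $\Q$ with infinitesimal character $(d,0,-d)$. All $L$-functions have their center at $\half$.

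\begin{theorem}\label{main}
Let $\lambda\neq0$ with $|\lambda|$ even and put $(a,b,c)=\lambda+(3,2,1)$. Up to semisimplification, $H^\bullet_c(\A_3,\V_\lambda)$ is the sum of the cuspidal cohomology $H^\bullet_\cusp(\A_3,\V_\lambda)$ and the following classes.

\medskip\noindent
\textup{(i)} For each odd $r\in\{a,b,c\}$, with $x>y$ the other two entries:
\[
\begin{array}{clccc}
 & & \multicolumn{3}{c}{\text{degree}}\\
\text{row}&\text{class} & r=a & r=b & r=c\\
\midrule
1& H^k_\cusp(\A_2,\V_{x-2,y-1}) & k+1 & k+2 & k+3\\
2& s_{x-y+1}\,S[r+1] & 5&4&3\\
3& s_{x+y+1}\,S[r+1]\,\Lf^y & 6&5&6\\
4& s_{x-y+1} & 3&4&3\\
5& s_{x+y+1}\,\Lf^y & 4&5&6\\
6& S[r+1],\ \text{if $x$ is odd and $x>y+1$} & 5&4&3\\
7& S[r+1],\ \text{if $x$ is even and $x=y+1$} & 6&&4
\end{array}
\]
The following summands are to be multiplied by $\Lf$ and moved up by one degree.
\begin{itemize}
\item If $r=1$: the endoscopic summand $s_{a+b+1}S[a-b+1]\Lf^b$ of row 1, all of row 4, and, provided $a>b+1$, all of row 5.
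\item If $r>1$ and $x=y+1$: the summands of row 3 given by eigenforms $f\in S_{x+y+1}$, $h\in S_{r+1}$ with $L(\half,f\times\Sym^2h)\neq0$, and the summands of row 5 given by eigenforms $f\in S_{x+y+1}$ with $L(\half,f)\neq0$.
\end{itemize}
If $r=1$ and $a=b+1$, row 5 is replaced by $s_{2a}\Lf^{b+2}$ in degree $8$, together with $\Lf^b+\Lf^{b+1}$ in degree $6$ for each eigenform $f\in S_{2a}$ with $L(\half,f)=0$.

\medskip\noindent
\textup{(ii)} In each of two consecutive degrees:
\[
\begin{array}{lll}
\text{condition}&\text{class}&\text{degrees}\\
\midrule
a+c=2b & t_{b-c} & 3\text{ and }4\\
a-c=2b & t_{b+c}\,\Lf^c & 4\text{ and }5\\
a-b=2c & t_{b+c}\,\Lf^b & 5\text{ and }6
\end{array}
\]

\noindent
\textup{(iii)} At most two further Tate classes:
\[
\begin{array}{ll}
\text{condition}&\text{class}\\
\midrule
\text{all $\lambda_i$ even, }\lambda_1>\lambda_2>\lambda_3>0 & 1\text{ in degree }3\\
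\text{all $\lambda_i$ even, }\lambda_1>\lambda_2>\lambda_3=0 & \Lf\text{ in degree }4\\
\lambda_2=\lambda_3=0 & \Lf^2\text{ in degree }5,\ \Lf^3\text{ in degree }7\\
\lambda_1=\lambda_2=\lambda_3 & 1\text{ in degree }6\\
\lambda_2=\lambda_3\text{ odd} & 1\text{ in degree }4\\
\lambda_1=\lambda_2\text{ odd, }\lambda_3>0 & 1\text{ in degree }4\\
\lambda_1=\lambda_2\text{ odd, }\lambda_3=0 & \Lf\text{ in degree }5
\end{array}
\]
\end{theorem}

The case $\lambda=0$ is due to Hain \cite{Hain}, and the groups in row 1 are given in \cite{Pet}. The group $H^j_\cusp(\A_3,\V_\lambda)$ is pure of weight $j+|\lambda|$. So by Theorem~\ref{main} it can be read off from the Euler characteristic $e_c(\A_3,\V_\lambda)$. A formula for this Euler characteristic was found by Bergstr\"om, Faber and van der Geer \cite{BFG} by counting curves over finite fields, and was proved by Ta\"ibi \cite{Tai}.

The theorem belongs to the problem of passing from point counts to cohomology. Wennink \cite{Wen} counted the trigonal curves of genus 5, using a sieve like the one for plane quartics in \cite{Ber}, with the cohomology of $\overline{\M}_5$ as the goal. That goal is reached in \cite{BCPS}. On a space that is not proper, a count neither gives the degrees of the classes nor excludes cancellation between them. These questions were settled for the trigonal locus of genus 5 by Zheng \cite{Zhe}, and by computer for $\M_5$ and $\M_{3,3}$ by Bergstr\"om and Wennink \cite{BW}. The rational cohomology of $\A_4$ and $\A_5$ is computed in \cite{A45}.

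These results treat one space at a time. To handle any number of marked points, or any fibre power of the universal family, one needs all local systems. This had been achieved for $\A_1$ by Eichler and Shimura and for $\A_2$ by Petersen \cite{Pet}, building on Harder \cite{Har}. Theorem~\ref{main} is the next case. By the degeneration of the Leray spectral sequence it also gives the cohomology of all fibre powers of the universal abelian threefold.

There is real cancellation in genus 3. The classes in (ii) drop out of every point count. For instance, the symmetric square of the cusp form of weight 12 gives a class $\Lf^9$ in both $H^5_c$ and $H^6_c$ of $\V_{10,7,1}$. In general $t_d\geq s_{d+1}$, and Ash and Pollack \cite{AP} conjecture equality. We do not evaluate $t_d$, nor do we decide which central values vanish.

Our strategy starts from Franke's filtration on automorphic forms \cite{Fra}, which gives a spectral sequence with a small first page (Section~\ref{franke}). For regular $\lambda$ it is known to degenerate, see \cite{Fra,LS}. The work lies in finding the differentials for all other $\lambda$. We do this by comparing the restrictions of a class to different faces of the Borel--Serre boundary (Section~\ref{method}). Section~\ref{nores} treats the part without residual spectrum and Section~\ref{res} treats the rest. For earlier results on the contributions of maximal parabolic subgroups see \cite{vdG,GS}. Like \cite{Tai}, we use Arthur's classification \cite{Art}.

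The proof is completed in Section~\ref{results}, where we also check the outcome against the point counts. In Section~\ref{curves} we compute the cohomology of the local systems of weight 4 on $\M_3$. These are the ones of highest weight needed for $\M_{3,4}$, which occurs in the stratification of $\overline{\M}_5$.

\section{Preliminaries.}

We fix $\lambda$ and $(a,b,c)$ as in Theorem~\ref{main}, so $a+b+c$ is even. We put $\V=\V_\lambda$, $\rho=(3,2,1)$, $\Gamma=\Sp_6(\Z)$ and $K=\mathrm{U}(3)$, and we identify $\overline{\Q}_\ell$ with $\mathbb{C}$. We will work with the ordinary cohomology $H^i=H^i(\A_3,\V)=H^i(\Gamma,\V)$. Poincar\'e duality reads
\begin{equation}\label{dual}
H^j_c(\A_3,\V)\cong(H^{12-j})^\vee\otimes\Lf^{a+b+c}.
\end{equation}
The virtual cohomological dimension of $\Gamma$ is 9, so
\begin{equation}\label{vcd}
H^i=0\quad\text{for } i\geq10.
\end{equation}

Let $P$ be a standard parabolic subgroup with Levi subgroup $M=\GL_{n_1}\times\dots\times\GL_{n_k}\times\Sp_{2m}$. By Kostant's theorem the cohomology of the corresponding face of the Borel--Serre boundary is
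\[
H^i(\Gamma\cap P,\V)=\bigoplus_\mu F^i(\mu),\qquad F^i(\mu)=H^{i-l(\mu)}(M(\Z),V_{\mu-\rho}).
\]
Here $\mu$ runs over the signed permutations of $(a,b,c)$ that decrease within each block and are positive in the symplectic block. The number $l(\mu)$ counts the positive roots that are negative on $\mu$, and $V_{\mu-\rho}$ is the representation of $M$ of highest weight $\mu-\rho$.

\begin{notation}
We regard the blocks as part of $\mu$. Linear blocks are separated by bars and the symplectic block follows a semicolon. So $(-a\,|-b\,;c)$ belongs to $\GL_1\times\GL_1\times\SL_2$.
\end{notation}

If $P\subset Q$, the restriction $H^i\to F^i(\mu)$ factors through one summand for $Q$, and the second map is restriction to a face for the Levi subgroup of $Q$. By Pink's theorem \cite{Pin} the restrictions are Galois equivariant. Here $F(\mu)$ is the tensor product of the cohomology of the linear blocks, with trivial action, the cohomology of a local system on $\A_m$, and $\Lf^e$, where $-e$ is the sum of the negative entries of $\mu$.

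\begin{definition}
The \emph{exponent} $\nu(\mu)\in\Q^3$ is obtained by replacing each entry in a linear block by minus the average of that block, and each entry in the symplectic block by $0$. We call $\mu$ \emph{positive} if the values of $\nu(\mu)$ on the linear blocks are positive and strictly decreasing.
\end{definition}

All automorphic representations below are unramified at all finite places and have a regular integral infinitesimal character, up to a twist. We recall the discrete ones for the blocks, with their relative Lie algebra cohomology. Note that the maximal compact subgroup of a linear block is $\mathrm{O}(n)$.

\begin{itemize}
\item For $\GL_1$ there is only the trivial representation. It has cohomology, in degree 0, exactly when the entry of $\mu-\rho$ is even.
\item For $\GL_2$ with entries $(u,v)$ there are the eigenforms in $S_{u-v+1}$, each with one class in degree 1. If $u=v+1$ there is the trivial representation. The coefficient is then a power of the determinant. There is one class, in degree 0 if this power is even and in degree 2 if it is odd.
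\item For $\GL_3$ the entries must form an arithmetic progression, say with difference $d$. There are $t_d$ cuspidal representations, each with one class in degree 2 and one in degree 3. If $d=1$ there is the trivial representation, with classes in degrees 0 and 5. The matrix $-1$ acts trivially because $|\lambda|$ is even.
\item For $\SL_2$ with entry $r$ the cuspidal representations give $S[r+1]$ in degree 1. If $r=1$ the trivial representation gives classes in degrees 0 and 2.
\end{itemize}

For $\Sp_4$ we use the following facts, see \cite{Pet,Har,Art}.

\begin{theorem}\label{genus2}
Consider $\Sp_4$ with entries $(x,y)$.
\begin{enumerate}
\item A cuspidal representation $\pi$ is of one of three types. In the general type the standard $L$-function $L(s,\pi)$ is entire. In the endoscopic type $L(s,\pi)=\zeta(s)L(s,f\times h)$ with $f\in S_{x+y+1}$ and $h\in S_{x-y+1}$. Each pair $(f,h)$ gives two representations, and together these contribute $s_{x+y+1}S[x-y+1]\Lf^y$ in degree 3. In both types $\pi_\infty$ is a discrete series. In the Saito--Kurokawa type $L(s,\pi)=\zeta(s)L(s+\half,f)L(s-\half,f)$ with $L(\half,f)=0$, and $\pi_\infty$ is a discrete series or has Langlands exponent $(\half,\half)$.
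\item The residual representations are the trivial one, for $(x,y)=(2,1)$, with classes in degrees $0,2,4,6$, and for $x=y+1$ one representation $\sigma_f$ for each eigenform $f\in S_{x+y+1}$ with $L(\half,f)\neq0$, with classes in degrees $2$ and $4$.
\item For such an $f$ the class of $\sigma_f$ in degree 2 has nonzero restriction to the face $(x,-y)$, and no class on $\A_2$ has nonzero restriction to the $f$-part of the face $(y,-x)$.
\end{enumerate}
\end{theorem}

The discrete spectrum of $\Sp_6$ computes the intersection cohomology $\IH^\bullet$ of the Satake compactification with coefficients in $\V$. We need the following part of its description.

\begin{theorem}[\cite{Art,Tai}]\label{arthur}
The Hecke eigenvalues of a discrete representation of $\Sp_6$ are given by a parameter $\bigoplus_i\pi_i[d_i]$ of dimension 7. Here $\pi_i$ is a self-dual cuspidal representation of a general linear group, and $\pi[d]$ is the sum of the twists $\pi|\cdot|^t$ for $t=\frac{d-1}2,\frac{d-3}2,\dots,\frac{1-d}2$. If the parameter has two summands, its Hecke eigenspace in $\IH^\bullet$ has dimension 4.
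\end{theorem}

\section{Franke's filtration.}\label{franke}

By the list above, the exponent of a $\GL_1$ or $\GL_3$ block that carries a discrete representation is one of $\pm a,\pm b,\pm c$. That of a $\GL_2$ block is half an odd integer. So no exponent lies on a wall, and Franke's results take a simple form.

\begin{theorem}[{\cite[Theorems 14, 18 and 19]{Fra}, \cite{FS}}]\label{filtration}
Let $\mathcal{F}$ be the space of automorphic forms for $\Gamma$ whose generalized infinitesimal character is that of $\V$.
\begin{enumerate}
\item We have $H^\bullet=H^\bullet(\mathfrak{g},K;\mathcal{F}\otimes\V)$, and $\mathcal{F}$ is a direct sum over cuspidal supports.
\item There is a finite increasing filtration of $\mathcal{F}$, compatible with this sum and indexed by the norm of $\nu$. Its quotients are the sums of the modules $\Ind_P(\pi\otimes e^\nu\otimes\Sym\,\mathfrak{a}_P^*)$, with $\pi$ in the discrete spectrum of $M$ and $\nu$ in the open positive chamber. The map from a filtration step onto such a module takes the part of exponent $\nu$ of the constant term along $P$.
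\item The cohomology of such a module with coefficients in $\V$ is $H^{\bullet-l(\mu)}(\mathfrak{m},K\cap M;\pi_\infty\otimes V_{\mu-\rho})$. Here $\mu$ is determined by $\nu=\nu(\mu)$ and the infinitesimal character of $\pi$, and $\mathfrak{m}$ is the Lie algebra of $M$ modulo its center.
\end{enumerate}
\end{theorem}

We call the spaces in (3) the \emph{pieces}. For each cuspidal support they form the first page of a spectral sequence converging to a summand of $H^\bullet$. The differentials raise the degree by 1 and lower the norm of the exponent. The pieces with $\nu=0$ make up $\IH^\bullet$.

Each support has one piece for which $\pi$ is cuspidal. We call it \emph{principal}. It is at the top of the filtration. For the support $\Sp_6$ it is cuspidal cohomology. The other nonzero principal pieces are found by running through the positive $\mu$ and applying the parity condition for $\GL_1$. In the table, $r$ is an odd entry of $(a,b,c)$ and $x>y$ are the other two. Three values of $l=l(\mu)$ refer to $r=a,b,c$.
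\begin{equation}\label{principal}
\begin{array}{cllll}
\text{type}&\mu & l & \text{degrees} & \text{image in }F(\mu)\\
\midrule
1&(-r\,;x,y) & 5,4,3 & l+k & H^k_\cusp(\A_2,\V_{x-2,y-1})\,\Lf^r\\
2&(-y,-x\,;r) & 5,6,7 & l+2 & s_{x-y+1}S[r+1]\Lf^{x+y}\\
3&(y,-x\,;r) & 4,5,4 & l+2 & s_{x+y+1}S[r+1]\Lf^{x}\\
4&(-y,-x)\text{ and }(-r) & 8,7,8 & l+1 & s_{x-y+1}\Lf^{x+y+r}\\
5&(y,-x)\text{ and }(-r) & 7,6,5 & l+1 & s_{x+y+1}\Lf^{x+r}\\
6&(-x\,|-y\,;r),\ x\text{ odd} & 6,7,8 & l+1 & S[r+1]\Lf^{x+y}\\
\GL_3&(-c,-b,-a),\ a+c=2b & 6 & 8,9 & t_{b-c}\Lf^{a+b+c}\\
\GL_3&(c,-b,-a),\ a-c=2b & 5 & 7,8 & t_{b+c}\Lf^{a+b}\\
\GL_3&(b,-c,-a),\ a-b=2c & 4 & 6,7 & t_{b+c}\Lf^{a+c}\\
\text{Borel}&(-a\,|-b\,|-c),\ \text{all }\lambda_i\text{ even} & 9 & 9 & \Lf^{a+b+c}
\end{array}
\end{equation}
In types 4 and 5 the two blocks are ordered so that $\mu$ is positive, and $l$ has the stated value in either case. Supports of type 6 with $x$ even, and the Borel support with some $\lambda_i$ odd, have a zero principal piece. They may still have other pieces.

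\begin{lemma}\label{whichres}
A residual representation of $\Sp_6$ can only occur in a support of type 1 with $r=1$, of type 3 with $x=y+1$, or of type 5 with $r=1$ and $x=y+1$.
\end{lemma}
\begin{proof}
A linear block $\tau$ with exponent $t>0$ in the support contributes $\tau|\cdot|^t$ and $\tau^\vee|\cdot|^{-t}$ to the parameter. By Theorem~\ref{arthur} and strong multiplicity one, all the twists $\tau|\cdot|^{t-1},\dots,\tau|\cdot|^{1-t}$ must occur as well. So a $\GL_2$ block has $t=\half$, which means that it is $(y,-y-1)$, and there is no $\GL_3$ block. A single $\GL_1$ block has $t=1$. In type 6 the remaining summand is the cuspidal representation $\Sym^2h$, so the trivial character is missing. The Borel support forces $(a,b,c)=(3,2,1)$, which we have excluded.
\end{proof}

\section{The restriction method.}\label{method}

\begin{definition}
A class in a piece with $\nu\neq0$ is \emph{visible} if its image in $F(\mu)$ is nonzero.
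\end{definition}

Cuspidal classes of the blocks, classes of degree 0, and the classes of degree 2 of $\sigma_f$ and of the trivial representation of $\Sp_4$ are nonzero in the cohomology of the arithmetic group. So products of these are visible.

Restriction to a face is induced by the constant term. By Theorem~\ref{filtration}(2), a permanent cycle therefore gives a class in $H^\bullet$ whose restriction to $F(\mu)$ is the image of that cycle. This restriction is zero on the lower filtration steps. We will find that all surviving classes with $\nu\neq0$ are visible. So the induced filtration on $H^\bullet$ is given by the kernels of restriction maps. Hence it is Galois stable, and \emph{the Galois action on the surviving classes is the one on their images in $F(\mu)$}.

The same observation forces differentials to be nonzero.

\begin{lemma}\label{obstruction}
Every class in $H^\bullet$ restricts to zero in
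\begin{enumerate}
\item[(a)] $F(\mu)$, if $\mu$ ends with the linear block $(-1)$;
\item[(b)] $F(\mu)$, if $\mu$ has adjacent linear blocks $(-u-1\,|-u)$;
\item[(c)] the $f$-part of $F(\mu)$, if $\mu$ ends with the linear block $(y,-y-1)$ and $L(\half,f)\neq0$;
\item[(d)] $F^8(-a\,|-2\,;1)$.
\end{enumerate}
In particular a visible class with its image in one of these spaces is not a permanent cycle.
\end{lemma}
\begin{proof}
Factor the restriction through the face in which the indicated entries form one block, of type $\SL_2$, $\GL_2$, $\Sp_4$ and $\Sp_4$ respectively. By the K\"unneth formula it suffices to consider this block. In (a) and (b) the coefficients are trivial on $\SL_2$ and the face is in degree 1, and $H^1(\SL_2(\Z),\Q)=0$. Case (c) is Theorem~\ref{genus2}(3). In (d) we use $H^3(\A_2,\Q)=0$.
\end{proof}

Next we look at residual classes. The principle that they survive in their lowest degree and die in their highest degree is due to Rohlfs and Speh \cite{RS}. We prove the cases we need. Let $J$ be an irreducible $(\mathfrak{g},K)$-module with the infinitesimal character of $\V$ and with Langlands exponent $\nu$. It is the unique irreducible submodule of a module $I$ induced from a tempered representation twisted by $e^{-\nu}$. We abbreviate $H^i(\mathfrak{g},K;J\otimes\V)$ to $H^i(J)$.

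\begin{lemma}\label{local}
Let $\nu$ be $(\half,\half,0)$, $(1,0,0)$ or $(1,\half,\half)$, and put $q=5,5,4$ respectively. Then $H^i(J)=0$ for $i<q$ and $H^q(J)\to H^q(I)$ is injective. It is bijective if $q=4$.

Suppose $J$ is unitary. If $q=5$, it has one class in each of the degrees $5,7$. If $q=4$ and $H^4(I)\neq0$, it has four classes, in degrees $4,6,6,8$.
\end{lemma}
\begin{proof}
The weights $\mu$ that can contribute to $H^\bullet(I)$ are $(y+1,-y\,;r)$, $(1\,;a,b)$ and $(1\,|\,a,-b)$. They have $l(\mu)=3,2,3$, and the tempered representation has its cohomology in degree $2,3,1$. So $H^i(I)=0$ for $i<q$ by \cite[III.3.3]{BoWa}.

The constituents of $I/J$ have strictly smaller exponents in the dominance order \cite[IV.4.13]{BoWa}. With our infinitesimal character, the only possible exponents up to $(1,\half,\half)$ are
\[
0<(\half,\half,0)<(1,0,0)<(1,\half,\half).
\]
Exponent $0$ means a discrete series, whose cohomology is in degree 6. By induction along this chain we get $H^i(I/J)=0$ for $i\leq4$. The first two statements follow from the long exact sequence.

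If $J$ is unitary, it is a module $A_\mathfrak{q}(\lambda)$ by \cite{SR}. By \cite{VZ} its cohomology is that of a compact Hermitian symmetric space, centered at degree 6. This space belongs to a Levi subgroup whose roots are orthogonal to $\lambda$. It is not a point, because $J$ is not tempered. If $q=5$ it must be $\mathbb{P}^1$. If $q=4$ it has dimension 2. In that case $\lambda_1=\lambda_2>\lambda_3=0$, so the roots orthogonal to $\lambda$ have type $A_1\times A_1$ and the space is $\mathbb{P}^1\times\mathbb{P}^1$.
\end{proof}

\begin{lemma}\label{topdies}
Let $R^\bullet\subset\IH^\bullet$ be a Hecke eigenspace. If $R^q$ restricts injectively to a face, then $R^q$ injects into $H^q$ and $R^{12-q}$ maps to zero in $H^{12-q}$.
\end{lemma}
\begin{proof}
The first claim is clear. Compactly supported classes restrict to zero on all faces. So the image of $H^q_c\to\IH^q$, which is Hecke stable, has no component in $R^q$. The annihilator of this image is the kernel of $\IH^{12-q}\to H^{12-q}$, and different eigenspaces are orthogonal.
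\end{proof}

Finally we need to move between the two faces of $\GL_3$. This is the simplest case of the relation between Eisenstein classes and ratios of $L$-values studied by Harder and Raghuram \cite{HR}. Let $D$ be the component at infinity of an eigenform $f$. Its weight is at least 12, so by \cite{Spe}
\begin{equation}\label{irreducible}
\text{the representations of $\GL_3(\mathbb{R})$ induced from $D|\cdot|^{\pm1/2}\otimes1$ are irreducible.}
\end{equation}

\begin{lemma}\label{gl3}
Let $a=b+1$ and $c=1$, and let $f\in S_{2a}$ be an eigenform with $L(\half,f)\neq0$. Then every class in $H^\bullet$ restricts to zero in the $f$-parts of $F(-1\,|\,a,-b)$ and $F(b,-a\,|\,1)$.
\end{lemma}
\begin{proof}
Let $\mu$ be one of these two weights and let $\mu'$ be obtained by exchanging its blocks. The restrictions to $F(\mu)$ and $F(\mu')$ factor through the same summand for $M=\GL_3$.

The cuspidal support of $\GL_3$ given by $f$ and the trivial character contains no residual representation. So its cohomology consists of the principal piece, which is a line. It is spanned by an Eisenstein class induced from $\mu$, at the point where the two exponents differ by $\half$. The restriction of this class to $F(\mu')$ is given by the standard intertwining operator. At the finite places this operator contributes $L(\half,f)/L(\frac32,f)\neq0$. At infinity it converges and is nonzero, so it is an isomorphism by \eqref{irreducible}. Both weights have length 1 with respect to $\GL_3$. So the class lies in the lowest degree of both induced representations, and there their cohomology is the $f$-part of the face.

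Hence a class that is nonzero in the $f$-part of $F(\mu)$ is nonzero in that of $F(\mu')$. But $\mu'$ is $(a,-b\,|-1)$ or $(1\,|\,b,-a)$. This contradicts Lemma~\ref{obstruction}(a) or (c).
\end{proof}

\section{The case of no residual spectrum.}\label{nores}

In this section we treat the supports that are not listed in Lemma~\ref{whichres}. For types 1, 2, 3 and $\GL_3$ the parabolic subgroup is maximal. So the principal piece is the only piece, and it survives.

\begin{lemma}\label{type45}
Consider a support of type 4 or 5, given by an eigenform $f$, that is not listed in Lemma~\ref{whichres}. It contributes one class. This is the principal class, except in the following cases.
\[
\begin{array}{lll}
\text{case}&\text{class}&\text{degree}\\
\midrule
\text{type 4, } r=1 & \Lf^{a+b} & 8\\
\text{type 5, } r=1 & \Lf^{a} & 5\\
\text{type 5, } x=y+1,\ L(\half,f)\neq0 & \Lf^{y+r} & 7\text{ if }r=a,\quad 5\text{ if }r=c
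\end{array}
\]
\end{lemma}
\begin{proof}
A second piece requires the trivial representation of $\SL_2$ or the representation $\sigma_f$ of $\Sp_4$. This gives the three cases. The second piece belongs to $(-b,-a\,;1)$, $(b,-a\,;1)$ and $(-r\,;x,y)$ respectively. If the principal class has degree $i$, the second piece has one class in degree $i-1$ and one in degree $i+1$.

In the first two cases the exponent of the $\GL_2$ block is at least $\frac32$, so the principal $\mu$ ends with $(-1)$. In the third case it ends with $(y,-y-1)$. By Lemma~\ref{obstruction}(a) and (c) the principal class is not a permanent cycle. So it kills the class in degree $i+1$. The class in degree $i-1$ remains, and it is visible.
\end{proof}

\begin{lemma}\label{type6}
If $x>y+1$, the supports of type 6 contribute their principal pieces. If $x=y+1$ is odd, they contribute nothing. If $x=y+1$ is even, they contribute $S[r+1]\Lf^{x+y}$, in degree 6 for $r=a$ and in degree 8 for $r=c$.
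\end{lemma}
\begin{proof}
There is a second piece only if $x=y+1$. It is given by the trivial representation of $\GL_2$ and $\mu=(-y,-x\,;r)$. The coefficient on $\GL_2$ is $\det^{-y-3}$. If $x$ is even, this piece has degree $l(\mu)+1$ and is visible, and the principal piece is zero. If $x$ is odd, it has degree $l(\mu)+3$. The principal piece then has the same dimension and lies in degree $l(\mu)+2$. By Lemma~\ref{obstruction}(b) the differential between them is injective.
\end{proof}

\begin{lemma}\label{borel}
Under \eqref{dual}, the Borel support contributes the classes in Theorem~\ref{main}\textup{(iii)}.
\end{lemma}
\begin{proof}
All pieces come from trivial representations. They are as follows, with one class in each listed degree.
\[
\begin{array}{clll}
&\mu&\text{condition}&\text{degrees}\\
\midrule
B_0&(-a\,|-b\,|-c) & \text{all $\lambda_i$ even} & 9\\
B_1&(-b,-a\,|-c) & \lambda_1=\lambda_2 & 8\text{ if $\lambda_2$ is odd},\ 10\text{ if even}\\
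B_2&(-a\,|-c,-b) & \lambda_2=\lambda_3 & 8\text{ if $\lambda_2$ is odd},\ 10\text{ if even}\\
B_3&(-a\,|-b\,;1) & \lambda_3=0,\ \text{all $\lambda_i$ even} & 8,10\\
B_{12}&(-c,-b,-a) & \lambda_1=\lambda_2=\lambda_3 & 6,11\\
B_{13}&(-b,-a\,;1) & \lambda_1=\lambda_2,\ \lambda_3=0 & 7,9\text{ if $\lambda_2$ is odd},\ 9,11\text{ if even}\\
B_{23}&(-a\,;2,1) & \lambda_2=\lambda_3=0 & 5,7,9,11
\end{array}
\]

First suppose that some $\lambda_i$ is odd. If only $B_1$ or only $B_2$ is present, it gives $\Lf^{a+b+c}$ in degree 8. The one other nonzero case is that $B_1$ and $B_{13}$ are present. Then $B_1$ kills the class in degree 9 by Lemma~\ref{obstruction}(a). This leaves $\Lf^{a+b}$ in degree 7.

Now let all $\lambda_i$ be even. If $\lambda$ is regular we only have $B_0$. If exactly one of $B_1,B_2,B_3$ is present, then $B_0$ kills its class in degree 10 by \eqref{vcd}. This leaves nothing for $B_1$ and $B_2$, and $\Lf^{a+b}$ in degree 8 for $B_3$.

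Since $\lambda\neq0$, it remains to consider the cases where exactly two of them are present. If $B_3$ is one of the two, its class in degree 8 is not a permanent cycle, by Lemma~\ref{obstruction}(b) or (d). In all three cases the classes of degree at most 7 lie at the bottom of the filtration and cannot be hit. The classes of degree at least 8 have Euler characteristic zero, and none of them survives in degree 8, 10 or 11. So none survives in degree 9 either. For $B_{12}$ we are left with $\Lf^{a+b+c}$ in degree 6, for $B_{13}$ with nothing, and for $B_{23}$ with $\Lf^a$ and $\Lf^{a+1}$ in degrees 5 and 7. All surviving classes are visible.
\end{proof}

\section{The case of residual spectrum.}\label{res}

We now treat the three kinds of support in Lemma~\ref{whichres}. Recall that a standard intertwining operator at infinity is never the zero operator, as one sees on functions supported in the big cell. For tempered data it is holomorphic at positive exponents.

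\begin{lemma}\label{maximal}
In type 1 with $r=1$, the endoscopic part of the principal piece dies. In its place there is $s_{a+b+1}S[a-b+1]\Lf^b$ in degree 5.

In type 3 with $x=y+1$, the principal piece of $(f,h)$ dies if $L(\half,f\times\Sym^2h)\neq0$. In its place there is the $h$-part of $S[r+1]\Lf^y$ in degree 5.

All other principal pieces of these types survive.
\end{lemma}
\begin{proof}
The parabolic subgroup is maximal. So there is a residual representation exactly when the global intertwining operator has a pole, at $s=1$ in type 1 and at $s=\half$ in type 3. The finite places contribute
\[
\frac{L(s,\pi)}{L(s+1,\pi)}\qquad\text{and}\qquad
\frac{L(s,f\times\Sym^2h)\,\zeta(2s)}{L(s+1,f\times\Sym^2h)\,\zeta(2s+1)}.
\]
The operator at infinity is holomorphic. This also holds for a nontempered $\pi$ of Saito--Kurokawa type, since the operator then factors into three operators for tempered data, at $s+\half$, $s$ and $s-\half$. By Theorem~\ref{genus2}(1) and $L(1,f\times h)\neq0$, there is a pole in type 1 exactly when $\pi$ is endoscopic. In type 3 there is a pole exactly when the central value is nonzero. Without a pole the principal piece is the only piece.

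Suppose there is a pole. In both types the pair $(f,h)$ gives two cuspidal representations of $M$, with different discrete series at infinity. Together they give a principal piece of dimension 2 in degree 6, and two residual representations. By Lemma~\ref{local} the cohomology $R^\bullet$ of the latter has dimension 2 in degree 5 and in degree 7. Their parameter is $(f\otimes h)\oplus[3]$ or $f[2]\oplus\Sym^2h$, so $R^\bullet$ is a full Hecke eigenspace by Theorem~\ref{arthur}.

By Lemma~\ref{local} the constant term maps $R^5$ injectively to $F(1\,;a,b)$ or $F(x,-y\,;r)$. This identifies its Galois action. By Lemma~\ref{topdies} the space $R^5$ survives and $R^7$ is killed. Only the principal piece can kill it, so that piece dies.
\end{proof}

The last case is the most delicate one. Here the residual representation exists whether or not the central value vanishes.

\begin{lemma}\label{existence}
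Let $a=b+1$ and $c=1$, and let $f\in S_{2a}$ be an eigenform. The support of type 5 given by $f$ and $r=1$ contains exactly one residual representation. Its cohomology $R^\bullet$ is a Hecke eigenspace with classes in degrees $4,6,6,8$. The line $R^4\cong\Lf^b$ survives and $R^8$ is killed.
\end{lemma}
\begin{proof}
Let $E(s)$ be the Eisenstein series induced from $f|\cdot|^s\otimes1$ on $\GL_2\times\SL_2$. Its cuspidal constant terms have the four exponents
\[
(s,s,-1),\qquad(-1,s,s),\qquad(-1,-s,-s),\qquad(-s,-s,-1).
\]
The first term is the inducing section. The second is given by an intertwining operator for $\GL_3$ at $s+1$. Both are holomorphic at $s=\half$. In the fourth term the finite places contribute
\[
\frac{L(s-1,f)\,\zeta(2s)}{L(s+2,f)\,\zeta(2s+1)}.
\]
By the functional equation $L(-\half,f)\neq0$. So $E(s)$ has a pole at $s=\half$. Only the last two exponents can occur in its leading coefficient. By Langlands' criterion this coefficient is square integrable.

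Take an irreducible summand of the representation it generates, and let $J$ be its component at infinity. By \eqref{irreducible} the modules induced from the last two exponents are isomorphic. So a constant term embeds $J$ in the module $I$ of Lemma~\ref{local} with $\nu=(1,\half,\half)$. The group $H^4(I)$ is the $f$-part of $F(1\,|\,a,-b)$ or of $F(a,-b\,|\,1)$, and both are $\Lf^b$. Lemma~\ref{local} now gives the degrees $4,6,6,8$ and shows that $R^4$ restricts isomorphically to this line. The parameter is $f[2]\oplus[3]$, so by Theorem~\ref{arthur} these four classes fill the eigenspace. Lemma~\ref{topdies} finishes the proof.
\end{proof}

\begin{lemma}\label{double}
The support in Lemma~\ref{existence} contributes $\Lf^b$ in degree 4. If $L(\half,f)=0$ it also contributes $\Lf^{b+1}+\Lf^{b+2}$ in degree 6. There are no other classes.
\end{lemma}
\begin{proof}
From the bottom of the filtration to the top, the pieces are
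\[
\begin{array}{clll}
&\mu&\pi&\text{degrees}\\
\midrule
R&&\text{residual}&4,6,6,8\\
X&(b,-a\,;1)&f\otimes1&5,7\\
Y&(-1\,;a,b)&1\otimes\sigma_f&5,7\\
Z&(-1\,|\,b,-a)&1\otimes f&6
\end{array}
\]
where $Y$ is present only if $L(\half,f)\neq0$.

\medskip\noindent\textbf{The central value is zero.}
Only $X^7$ can kill $R^8$, so $d\colon X^7\to R^8$ is an isomorphism. Hence $Z^6$ cannot hit $X^7$. It has no other target, so it survives. It is visible and gives $\Lf^{a+1}=\Lf^{b+2}$.

The differentials commute with multiplication by the K\"ahler class $\omega\in H^2(\mathfrak{g},K;\mathbb{C})$. This class acts on $X$ through its restriction to $M$, which is nonzero on the factor $\SL_2$. So $\omega X^5=X^7$, and therefore $d\colon X^5\to R^6$ is nonzero.

One class of $R^6$ remains. It is a quotient of $\IH^6$, so it is a character of weight $6+|\lambda|=2b+2$. By \cite{FC} it is unramified away from $\ell$ and crystalline at $\ell$. So it is $\Lf^{b+1}$.

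\medskip\noindent\textbf{The central value is nonzero.}
Suppose $Y^5$ were a permanent cycle. By Theorem~\ref{genus2}(3) we would get a class in $H^5$ that is nonzero in the $f$-part of $F(-1\,|\,a,-b)$. If $X^5$ were a permanent cycle we would get a class that is nonzero in the $f$-part of $F(b,-a\,|\,1)$, because $H^0(\SL_2(\Z),\Q)$ restricts injectively to the cusp. Both are excluded by Lemma~\ref{gl3}. The only possible target for $X^5$ and $Y^5$ is $R^6$, so together they kill it.

By Lemma~\ref{obstruction}(c) the class $Z^6$ is not a permanent cycle. So it kills one of the two classes in degree 7. The other one must kill $R^8$. Only $R^4$ remains.
\end{proof}

\section{Combining results and verification.}\label{results}

\begin{proof}[Proof of Theorem~\ref{main}]
By Section~\ref{res} the residual spectrum fills whole Hecke eigenspaces of $\IH^\bullet$. So $H^\bullet_\cusp$ is the sum of the other eigenspaces. It is Galois stable, pure, and self-dual under \eqref{dual}.

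The remaining classes in $H^\bullet$ are those in \eqref{principal}, modified by Lemmas \ref{type45}, \ref{type6}, \ref{borel}, \ref{maximal} and \ref{double}. Those with $\nu\neq0$ are visible, as was required in Section~\ref{method}. Now apply \eqref{dual}.

Types 1 to 5 become rows 1 to 5. In Lemmas \ref{type45} and \ref{maximal} a principal class is replaced by a class of one degree lower and with one factor $\Lf$ less. After dualizing, these are the summands that are multiplied by $\Lf$ and moved up. Lemma~\ref{double} gives the replacement for row 5, and Lemma~\ref{type6} gives rows 6 and 7. The supports on $\GL_3$ give (ii) and Lemma~\ref{borel} gives (iii).
\end{proof}

As a check we compare with the formula of \cite{BFG,Tai}, which was not used in the proof. It says that $e_c(\A_3,\V_\lambda)$ is the sum of a term attached to Siegel cusp forms of degree 3 and
\begin{equation}\label{count}
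\sum_{r\text{ odd}}\pm\Big(e_c(\A_2,\V_{x-2,y-1})+e(x,y)\,S[r+1]\Big).
\end{equation}
The sign is $+$ for $r=b$ and $-$ otherwise, and
\[
e(x,y)=s_{x-y+1}-s_{x+y+1}(S[x-y+1]+1)\Lf^y+
\begin{cases}S[y+1]+1&x\text{ even},\\-S[x+1]&x\text{ odd}.\end{cases}
\]
In this formula only, one sets $s_2=-1$ and $S[2]=-\Lf-1$.

For regular $\lambda$ the alternating sum of the classes in Theorem~\ref{main} is \eqref{count} without the terms $s_{x+y+1}S[x-y+1]S[r+1]\Lf^y$. These have weight $6+|\lambda|$, so they belong to the cuspidal part. For $a=b+1$ and $c=1$, an eigenform $f\in S_{2a}$ of root number $+1$ contributes $\Lf^{b+2}$ to the term $r=1$ of \eqref{count}. One of root number $-1$ contributes $\Lf^{b+2}+\Lf^{b+1}+\Lf^b$ and its own Galois representation, because it has a holomorphic Saito--Kurokawa lift. This agrees with Lemma~\ref{double} and row 1.

\section{Curves of genus 3.}\label{curves}

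\begin{theorem}\label{m3}
The nonzero groups $H^j_c(\M_3,\V_\lambda)$ with $|\lambda|=4$ are
\[
\begin{array}{ll}
\lambda=(3,1,0):& H^5_c=1,\quad H^8_c=\Lf^4,\\
\lambda=(2,2,0):& H^6_c=\Lf^2,\quad H^9_c=\Lf^6,\\
\lambda=(2,1,1):& H^6_c=\Lf^2.
\end{array}
\]
In particular $\V_{4,0,0}$ has no cohomology on $\M_3$.
\end{theorem}
\begin{proof}
For even $|\lambda|$ the Torelli map identifies the cohomology of $\M_3$ with that of the complement of the products in $\A_3$. The map from $\A_2\times\A_1$ to the locus of products is finite, and it is injective away from the products of three elliptic curves. So there is a spectral sequence converging to $H_c^\bullet(\M_3,\V)$ with the columns
\[
H^\bullet_c(\A_3,\V)\xrightarrow{\ \alpha\ }H^\bullet_c(\A_2\times\A_1,\V)\xrightarrow{\ \beta\ }H^\bullet_c(\A_1^3,\V)^{S_2}/H^\bullet_c(\A_1^3,\V)^{S_3}.
\]

We write the degree of a class as a subscript. On $\A_1$ the constant sheaf gives $\Lf_2$, while $\V_2$ and $\V_4$ give $1_1$. By \cite{Pet}, on $\A_2$ the constant sheaf gives $\Lf^2_4+\Lf^3_6$, the systems $\V_{2,0}$ and $\V_{4,0}$ give $\Lf_3$, the system $\V_{1,1}$ gives $1_3$, and $\V_{3,1}$ and $\V_{2,2}$ give nothing. Up to Tate twists, the summands of $\V$ on $\A_2\times\A_1$ with both weights even are
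\begin{align*}
(4,0,0):&\quad \V_{4,0}\boxtimes1,\ \V_{2,0}\boxtimes\V_2,\ 1\boxtimes\V_4,\\
(3,1,0):&\quad \V_{3,1}\boxtimes1,\ \V_{2,0}\boxtimes\V_2,\ \V_{1,1}\boxtimes\V_2,\ \V_{2,0}\boxtimes1,\ 1\boxtimes\V_2,\\
(2,2,0):&\quad \V_{2,2}\boxtimes1,\ \V_{2,0}\boxtimes\V_2,\ \V_{1,1}\boxtimes1,\ 1\boxtimes1,\\
(2,1,1):&\quad \V_{1,1}\boxtimes\V_2,\ \V_{2,0}\boxtimes1,\ \V_{1,1}\boxtimes1.
\end{align*}
Branching once more to $\A_1^3$ and using Theorem~\ref{main} for the first column, we obtain
\[
\begin{array}{clll}
\lambda&\A_3&\A_2\times\A_1&\A_1^3\\
\midrule
(4,0,0)&\Lf^2_5+\Lf^3_7&\Lf_4+2\Lf^2_5+\Lf^3_7&\Lf_4+\Lf^2_5\\
(3,1,0)&0&1_4+\Lf_4+2\Lf^3_5+\Lf^4_7&\Lf_4+2\Lf^3_5\\
(2,2,0)&0&\Lf_4+\Lf^2_5+\Lf^5_6+\Lf^6_8&\Lf_4+\Lf^5_6\\
(2,1,1)&1_4&1_4+\Lf^2_5+\Lf^3_5&\Lf^3_5
\end{array}
\]
The theorem follows once we show that $\alpha$ is injective and $\beta$ is surjective.

For $g=2,3$ and $k=2,4$, the classes in $H^\bullet_c(\A_g,\V_{k,0,\dots})$ come from the boundary face over $\A_{g-1}$. They are the coboundaries of $H^\bullet_c(\A_{g-1})$ tensored with the highest weight vector. The generator of $H^1_c(\A_1,\V_k)$ arises from the cusp in the same way. So these classes restrict isomorphically to the summand $H^\bullet_c(\A_{g-1})\otimes H^1_c(\A_1,\V_k)$. This shows that $\alpha$ is injective for $(4,0,0)$. For $(2,1,1)$ it is injective because $H^4_c(\M_3,\V)=0$ by \cite{Harer}.

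By the case $g=2$ of this remark, and because $H^4_c(\A_2)\cong H^4_c(\A_1^2)$, the classes in the middle column that match a class in the last column restrict injectively to $\A_1^3$. It remains to see when their images are $S_3$-invariant.

A class that comes from $\V_{k,0}\boxtimes\V_m$ with $k>0$ is nonzero in the summands of types $(k,0,m)$ and $(0,k,m)$ only. So it is not invariant. The class $\Lf^5_6$ is given by a vector fixed by $\Sp_4\times\SL_2$. If that vector were $S_3$-invariant, it would be fixed by $\Sp_6$. This settles all cases in which the target is a line.

Finally, suppose that a combination of the two classes $\Lf^3_5$ for $(3,1,0)$ were invariant. Then the copy of $\V_2\boxtimes1\boxtimes1$ inside $\V_{2,0}\boxtimes1$ would be fixed by the group $\Sp_4$ of the last two factors. Its highest weight vector would be killed by all three simple root vectors. It would generate a copy of $\V_{2,0,0}$ inside $\V_{3,1,0}$, which is impossible.
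\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Art} J. Arthur, \emph{The endoscopic classification of representations: orthogonal and symplectic groups}, AMS Colloq. Publ. 61, 2013.
\bibitem{AP} A. Ash and D. Pollack, Everywhere unramified automorphic cohomology for $\SL_3(\Z)$, \emph{Int. J. Number Theory} 4 (2008).
\bibitem{Ber} J. Bergstr\"om, Cohomology of moduli spaces of curves of genus three via point counts, \emph{J. Reine Angew. Math.} 622 (2008).
\bibitem{BCPS} J. Bergstr\"om, S. Canning, D. Petersen and J. Schmitt, Motivic Euler characteristics of moduli spaces of curves, arXiv:2610.09694.
\bibitem{BFG} J. Bergstr\"om, C. Faber and G. van der Geer, Siegel modular forms of degree three and the cohomology of local systems, \emph{Selecta Math.} 20 (2014).
\bibitem{BW} J. Bergstr\"om and T. Wennink, Deligne's weight spectral sequence and tautological cohomology of the moduli space of curves, arXiv:2603.26962.
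\bibitem{BoWa} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., AMS, 2000.
\bibitem{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.
\bibitem{Fra} J. Franke, Harmonic analysis in weighted $L_2$-spaces, \emph{Ann. Sci. \'Ecole Norm. Sup.} 31 (1998).
\bibitem{FS} J. Franke and J. Schwermer, A decomposition of spaces of automorphic forms, and the Eisenstein cohomology of arithmetic groups, \emph{Math. Ann.} 311 (1998).
\bibitem{vdG} G. van der Geer, Rank one Eisenstein cohomology of local systems on the moduli space of abelian varieties, \emph{Sci. China Math.} 54 (2011).
\bibitem{GS} N. Grbac and J. Schwermer, On residual cohomology classes attached to relative rank one Eisenstein series for the symplectic group, \emph{Int. Math. Res. Not.} (2011).
\bibitem{Hain} R. Hain, The rational cohomology ring of the moduli space of abelian 3-folds, \emph{Math. Res. Lett.} 9 (2002).
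\bibitem{Har} G. Harder, The Eisenstein motive for the cohomology of $\mathrm{GSp}_2(\Z)$, in \emph{Geometry and arithmetic}, EMS, 2012.
\bibitem{HR} G. Harder and A. Raghuram, \emph{Eisenstein cohomology for $\GL_N$ and the special values of Rankin--Selberg $L$-functions}, Ann. of Math. Studies 203, 2020.
\bibitem{Harer} J. Harer, The virtual cohomological dimension of the mapping class group of an orientable surface, \emph{Invent. Math.} 84 (1986).
\bibitem{LS} J.-S. Li and J. Schwermer, On the Eisenstein cohomology of arithmetic groups, \emph{Duke Math. J.} 123 (2004).
\bibitem{Pet} D. Petersen, Cohomology of local systems on the moduli of principally polarized abelian surfaces, \emph{Pacific J. Math.} 275 (2015).
\bibitem{Pin} R. Pink, On $\ell$-adic sheaves on Shimura varieties and their higher direct images in the Baily--Borel compactification, \emph{Math. Ann.} 292 (1992).
\bibitem{RS} J. Rohlfs and B. Speh, Pseudo Eisenstein forms and the cohomology of arithmetic groups III: residual cohomology classes, in \emph{On certain $L$-functions}, Clay Math. Proc. 13, 2011.
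\bibitem{SR} S. Salamanca-Riba, On the unitary dual of real reductive Lie groups and the $A_\mathfrak{q}(\lambda)$ modules: the strongly regular case, \emph{Duke Math. J.} 96 (1999).
\bibitem{Spe} B. Speh, The unitary dual of $\GL(3,\mathbb{R})$ and $\GL(4,\mathbb{R})$, \emph{Math. Ann.} 258 (1981).
\bibitem{Tai} O. Ta\"ibi, The Euler characteristic of $\ell$-adic local systems on $\A_n$, preprint, 2025.
\bibitem{VZ} D. Vogan and G. Zuckerman, Unitary representations with non-zero cohomology, \emph{Compositio Math.} 53 (1984).
\bibitem{Wen} T. Wennink, Counting the number of trigonal curves of genus 5 over finite fields, arXiv:1701.00375.
\bibitem{Zhe} A. Zheng, Rational cohomology of the moduli space of trigonal curves of genus 5, arXiv:2007.12150.
\bibitem{A45} \emph{The rational cohomology of $\A_4$ and $\A_5$}, arXiv:2612.28902.
\end{thebibliography}

\end{document}
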